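\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Bn}{\mathbb{B}^n}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{The Blaschke Condition for Quasiregular Mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the sets of uniqueness for bounded quasiregular mappings of the unit ball in all dimensions $n\ge3$. A nonconstant mapping of this kind vanishing on a given sequence exists if and only if the sequence satisfies the Blaschke condition with respect to some doubling measure on the sphere.
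\end{abstract}

\section{Introduction}

Let $f:\Bn\to\R^n$ be a nonconstant quasiregular mapping; the definitions are in Section 2. We say that $f$ \emph{vanishes on} a sequence $(a_j)$ in $\Bn$ if each $a_j$ is a zero of $f$ whose local index is at least the number of times it occurs in the sequence. By Blaschke's theorem, some nonconstant bounded analytic function in the disk vanishes on $(a_j)$ exactly when $\sum_j(1-|a_j|)<\infty$. This fact underlies the classical theory of Hardy spaces. The formal analog of the condition in $\Bn$ is
\begin{equation}\label{classical}
\sum_j(1-|a_j|)^{n-1}<\infty .
\end{equation}

An $H^p$-theory in space was developed for quasiconformal mappings by Zinsmeister \cite{Z} and by Astala and Koskela \cite{AK}, and with weights by Benedict, Koskela and Li \cite{BKL}. For injective mappings the question of zeros does not arise. Adamowicz and Gonz\'alez \cite{AG} extended parts of the theory to quasiregular mappings. Their main theorem assumes that $f$ omits the origin and, as in \cite{KMV}, that its multiplicity grows slowly. To our knowledge it has not been known whether \eqref{classical} is necessary, or whether it is sufficient, when $n\ge3$. The planar tools are missing: there is no Sto\"{\i}low factorization, the equation for $\log|f|$ is nonlinear, and mappings cannot be multiplied.

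We prove the following counterpart of Blaschke's theorem. Here $S_x$ is the shadow of $x$, a spherical cap of radius comparable to $1-|x|$.

\begin{theorem}\label{main}
Let $n\ge3$ and let $(a_j)$ be a sequence in $\Bn$. The following two conditions are equivalent.
\begin{enumerate}
\item[(i)] Some nonconstant bounded quasiregular mapping $f:\Bn\to\R^n$ vanishes on $(a_j)$.
\item[(ii)] There is a doubling measure $\mu$ on $\Sn$ such that $\sum_j\mu(S_{a_j})<\infty$.
\end{enumerate}
In each implication, the dilatation of $f$ or the doubling constant of $\mu$ is bounded in terms of the other one and $n$.
\end{theorem}

No separation of the points is assumed. The mapping in (i) is allowed to have further zeros, so the theorem describes the sets of uniqueness. For $n=2$ the statement follows from Blaschke's theorem, the Sto\"{\i}low factorization and the Beurling--Ahlfors extension.

\begin{corollary}\label{cor}
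Let $n\ge 3$. Condition \eqref{classical} implies (i), with a dilatation depending only on $n$, but (i) does not imply \eqref{classical}. Moreover, there are two sequences that satisfy (i) and whose union does not.
\end{corollary}

The closest earlier existence result that we know is due to Pankka and Wu \cite{PW}, who prescribe finitely many finite fibers of a quasiregular self-map of $\mathbb S^n$. Their work continues the constructions of Rickman \cite{R1}, Berstein and Edmonds \cite{BE}, Heinonen and Rickman \cite{HR}, and Drasin and Pankka \cite{DP}. We do not use these theorems, but we borrow two ideas from this tradition: Alexander's way of turning a simplex inside out, and the addition of sheets along slits.

Our main tool, Lemma \ref{engine}, removes the folds of a piecewise linear map with uniform control of the dilatation. It passes the folds on towards infinity, somewhat as in \cite{BW}. We apply it twice and obtain $f$ as a composition. The second application uses the observation of Crandall and Zhang \cite{CZ} that sums of the functions $\log|y-a|$ are $n$-subharmonic. For the necessity of (ii), we build a random walk from $\log|f|$ and take its exit distribution. The doubling property of such distributions belongs to Ancona's theory \cite{An}; we prove what we need by the box argument of Bass and Burdzy \cite{BB}.

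\section{Background and Preliminaries}

From now on $n\ge3$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Shadows and Doubling Measures}

The shadow $S_x$ is the radial projection of $B(x,(1-|x|)/2)\setminus\{0\}$ to $\Sn$. A probability measure $\mu$ on $\Sn$ is \emph{doubling} if $\mu(B(\omega,2r))\le C_\mu\,\mu(B(\omega,r))$ for all $\omega\in\Sn$ and $r>0$. We write $d$ for the hyperbolic distance in $\Bn$ and $B_d(x,s)$ for closed hyperbolic balls.

Integrability can be improved by changing the doubling measure.

\begin{lemma}\label{tilt}
Let $\mu$ be doubling, $0\le F\in L^1(\mu)$ and $1<q<\infty$. Then $F\in L^q(\tilde\mu)$ for a doubling measure $\tilde\mu$ whose constant depends only on $n$, $C_\mu$ and $q$.
\end{lemma}

\begin{proof}
We may assume that $F\ge1$. Let $\phi$ be the square root of the maximal function of $F$ with respect to $\mu$. By the Coifman--Rochberg theorem \cite{CR}, whose proof applies to doubling measures, the mean of $\phi$ over a cap is at most $C$ times its essential infimum there. Let $s=2(q-1)$. By Jensen's inequality, the mean of $\phi^{-s}$ over a cap $B$ is at least $c\operatorname{ess\,sup}_{2B}\phi^{-s}$. Hence $\phi^{-s}d\mu$, normalized, is doubling. Finally, $F^q\phi^{-s}\le F$ almost everywhere.
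\end{proof}

\subsection{Quasiregular Mappings}

A continuous map $f\in W^{1,n}_{loc}$ is \emph{$K$-quasiregular} if $|Df|^n\le KJ_f$ almost everywhere. We refer to \cite{R2} for the basic theory. If $f$ is nonconstant and has local index $i(a,f)$ at $a$, then by \cite[III.4.7]{R2}
\begin{equation}\label{index}
|f(y)-f(a)|\ge c\,|y-a|^{(Ki(a,f))^{1/(n-1)}}\qquad\text{for $y$ near $a$}.
\end{equation}

Let $f:\Bn\to\Bn$ be nonconstant and $K$-quasiregular. Then $\log(1/|f|)$ is $\mathcal A$-superharmonic for an operator $\mathcal A$ of $n$-Laplace type whose structure constants depend only on $n$ and $K$. Its Riesz measure is $c_n\sum_{f(a)=0}i(a,f)\delta_a$; see \cite[Chapter 14]{HKM} and \cite{EL}. We need two standard estimates, with constants depending only on $n$ and $K$.

\begin{lemma}\label{pde}
(a) Let $u\ge0$ be $\mathcal A$-superharmonic in $B_d(x,9)$, with Riesz measure $\nu$, and let $m=\inf_{B_d(x,1)}u$. Then $\nu(B_d(x,1))\le Cm^{n-1}$, and $\inf_{B_d(y,1)}u\le Cm$ whenever $d(x,y)\le3$.

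(b) Let $B$ be a Euclidean ball, $\xi\in\partial B$ and $G=B\cap B(\xi,r)$. Let $u\ge0$ be $\mathcal A$-subharmonic in $G$, continuous in $\overline G$ and zero on $\partial B\cap\overline G$. Then $u(z)\le C(|z-\xi|/r)^\alpha\sup_Gu$ for $z\in G$, where $\alpha>0$.
\end{lemma}

Part (a) follows from the weak Harnack inequality \cite[Chapters 3 and 7]{HKM} and the lower Wolff potential bound \cite[Theorem 1.6]{KM}, applied in small balls. Part (b) is the boundary H\"older estimate of \cite[Chapter 6]{HKM} combined with the comparison principle.

\subsection{Cubes and Cells}\label{cubes}

Let $\Sigma=\partial[0,1]^n$ and let $M\ge3$ be an integer. The \emph{cubes} of generation $k\ge1$ are the $(n-1)$-cubes of side $M^{-k}$ that subdivide the faces of $\Sigma$. We regard $\Sigma$ itself as the only cube of generation $0$, with empty boundary. The \emph{children} of a cube are the cubes of the next generation contained in it.

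Attach the collar $\Sigma\times(0,1/M]$ to $[0,1]^n$ along $\Sigma\times\{1/M\}$. The result is bi-Lipschitz equivalent to $\Bn$, with $\Sigma\times\{0\}$ corresponding to $\Sn$, and we identify the two. It is tiled by the \emph{cells} $T_\Sigma=[0,1]^n$ and $T_Q=Q\times[M^{-k-1},M^{-k}]$, where $Q$ has generation $k\ge1$.

Let $\mu$ be doubling and let $Q$ have side $\ell$. It is well known that the $s\ell$-neighborhood of $\partial Q$, or of a point of $Q$, has measure at most $Cs^\gamma\mu(Q)$ for $0<s\le1$. Here $C$ and $\gamma>0$ depend only on $n$ and $C_\mu$. So if $M$ is large in terms of $n$ and $C_\mu$, the following holds.
\begin{enumerate}
\item[(M)] Every family of children of $Q$ with total measure at least $\mu(Q)/100$ contains $2^n\cdot6\,n!$ pairwise disjoint cubes that do not meet $\partial Q$.
\end{enumerate}

\subsection{Piecewise Linear Maps of Finite Type}\label{finite}

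Let $\Omega$ be either the tiled ball above or a domain in $\R^n$ tiled by dyadic cubes, also called cells. Suppose that each cell $T$ carries a \emph{scale} $r(T)$, an integer power of $2$. Distances and lengths in $\Omega$ are called \emph{bounded} if they are uniformly bounded when counted in touching cells.

We consider data consisting of the tiling, the scales, labeled polyhedra in $\Omega$, piecewise linear (PL) maps into $\R^n$, and boxes in $\R^n$ attached to points of $\Omega$. The data have \emph{finite type} if, for each $m$, their restrictions to the $m$-neighborhoods of the cells $T$ fall into finitely many classes. Here we normalize by a similarity in $\Omega$ (a homothety in the dyadic case) and by a map $y\mapsto(y-y_0)/r(T)$ in the target.

We use the following principle throughout. Suppose that a step of a construction consists of boundedly many choices near each cell. Suppose also that each choice concerns only a bounded neighborhood of that cell and remains possible whatever other choices have been made. Color the cells with finitely many colors so that cells of the same color are far apart. Treat the colors one at a time, making the same choice in equivalent situations. Then finite type is preserved.

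For dyadic cubes we take as the color the generation and the integer coordinates modulo a large integer. The same rules then serve for all data with a common finite list of types. They are \emph{local}: the outcome near a cell depends only on the data within bounded distance of it.

A PL map is \emph{positive} if its Jacobian is positive on each $n$-simplex. A positive map of finite type is quasiregular, and its dilatation is determined by the list of types. Its fibers are discrete, so compactness gives the following.
\begin{enumerate}
\item[(D)] For each $\varepsilon>0$ there is $c>0$ such that a connected set meeting a cell $T$ has diameter at most $\varepsilon\diam T$ if its image has diameter at most $c\,r(T)$.
\end{enumerate}

\subsection{Slits}\label{slits}

We use general position, regular neighborhoods and two further facts from \cite{RS}. A PL homeomorphism between the boundaries of two PL balls extends to the balls. The closure of the complement of a PL $n$-ball in a PL $n$-sphere is a ball. In particular, removing from a ball a smaller ball that meets its boundary in an $(n-1)$-disk leaves a ball.

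A \emph{slit} is a bicollared $(n-1)$-dimensional PL submanifold with boundary. Cutting along it amounts to removing the interior of a \emph{lens}, that is, a bicollar pinched along the boundary of the slit. Suppose that a map $F$ takes neighborhoods of two disjoint slits positively and homeomorphically onto the same set, matching the slits. We may then cut along both slits and \emph{glue crosswise}, as for Riemann surfaces. This gives a new oriented PL manifold, on which $F$ is defined and has the same affine pieces as before. Topologically, two lenses are removed and their boundaries are identified. The identification extends to a homeomorphism between the lenses, namely the reflection in the slit.

\section{Proof of Theorem \ref{main}}

The first two lemmas prove that (i) implies (ii). In them $f:\Bn\to\Bn$ is nonconstant and $K$-quasiregular, and the constants depend only on $n$ and $K$. Let $X\ni0$ be a maximal $1$-separated set for the metric $d$. Set $g=\log(1/|f|)$. For $x\in X$, let $v(x)=\min_{B_d(x,1)}g$, and let $N(x)$ be the number of zeros of $f$ in $B_d(x,1)$, counted with their indices.

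\begin{lemma}\label{walk}
There are $\varepsilon\in(0,1)$ and a Markov kernel $P$ on $X$ such that $P(x,y)\ge c$ if $d(x,y)\le3$, $P(x,y)=0$ if $d(x,y)>C$, and, with $w(x)=(1-|x|)^\varepsilon$,
$$Pw\le\tfrac34w,\qquad Pv\le v-cN^{1/(n-1)}.$$
\end{lemma}

\begin{proof}
Let $\varepsilon=\min\{\alpha/2,1/10\}$. We claim that, for $\lambda>0$ and $z$ with $f(z)\ne0$, there is $y$ with $d(y,z)\le C$ and
\begin{equation}\label{mix}
w(y)/w(z)+\lambda\,(g(y)-g(z))\le1/2 .
\end{equation}
Put $\delta=1-|z|$ and $B=B(0,1-4^{-1/\varepsilon}\delta)$. Let $\xi\in\partial B$ be nearest to $z$, and let $G=B\cap B(\xi,L\delta)$ with $L>1$. Suppose that \eqref{mix} fails throughout $\overline G$. Then the $\mathcal A$-subharmonic function $u=(\lambda(g(z)-g)+1/4)^+$ is at most $(w/w(z)-1/4)^+$ there. So it vanishes on $\partial B\cap\overline G$, and Lemma \ref{pde}(b) gives
$$1/4=u(z)\le CL^{-\alpha}(L+1)^\varepsilon .$$
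This is false for large $L$, which proves the claim.

Given $x\in X$, take $z\in B_d(x,1)$ with $g(z)=v(x)$, and replace $y$ by a nearest point of $X$. Since $\log w$ is $\varepsilon$-Lipschitz and $e^{2\varepsilon}/2\le2/3$, the finite set
$$\{(w(y)/w(x),\,v(y)-v(x)):y\in X,\ d(x,y)\le C\}$$
contains, for every $\lambda>0$, a point $(a,b)$ with $a+\lambda b\le2/3$. By the separation theorem, its convex hull meets the quadrant $\{a\le2/3,\ b\le0\}$. This gives a kernel $P_0$ of bounded range with $P_0w\le\frac23w$ and $P_0v\le v$.

Let $P_1$ move from $x$ to a minimum point of $v$ in $X\cap B_d(x,10)$, and set $m=v-P_1v$. Let $P_2(x,\cdot)$ be uniform on $X\cap B_d(x,3)$. Lemma \ref{pde}(a), applied to $g-P_1v(x)$, shows that $N\le Cm^{n-1}$ and $P_2v\le v+Cm$. For small $\eta>0$, the kernel $P=(1-\eta-\eta^2)P_0+\eta P_1+\eta^2P_2$ has the required properties.
\end{proof}

\begin{lemma}\label{necessity}
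There is a doubling measure $\tilde\mu$ with $\sum_{x\in X}N(x)\tilde\mu(S_x)<\infty$.
\end{lemma}

\begin{proof}
Let $(Y_k)$ be the random walk with kernel $P$, and let $\Lambda$ be its total Euclidean length. We have $|Y_{k+1}-Y_k|\le C(1-|Y_k|)$ and $Pw\le\frac34w$, so $\mathbb E_y\Lambda^\varepsilon\le Cw(y)$. Thus the walk converges almost surely to a point of $\Sn$, and
\begin{equation}\label{travel}
\mathbb P_y\big(\Lambda>C(1-|y|)\big)\le1/2 .
\end{equation}
Let $\mu$ be the distribution of the limit when $Y_0=0$.

Fix $\omega\in\Sn$, $0<r\le1$ and $x\in X\cap B_d((1-r)\omega,1)$. Let $h(y)=h_x(y)$ be the probability that the walk started at $y$ visits $x$. We show that
\begin{equation}\label{green}
c\,h_x(0)\le\mu(B(\omega,r))\le\mu(B(\omega,2r))\le C\,h_x(0).
\end{equation}
From $x$, the walk comes within a small fixed multiple of $r$ from $\omega$ with probability at least $c$. Together with \eqref{travel}, this gives the first inequality. Following a chain of steps of length at most $3$, we also get
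\begin{equation}\label{chain}
h(y)\ge c\big((1-|y|)/r\big)^{C}\qquad\text{for }y\in X\cap B(\omega,C'r),
\end{equation}
for any fixed $C'$. In particular, we may assume that $r<1/4$.

Let $p(y)$ be the probability that the walk started at $y$ converges to a point of $B(\omega,2r)$. For $j\ge0$, set $r_j=(4-\frac1{j+1})r$ and
$$M_j=\sup\{p(y)/h(y):|y-\omega|\ge r_j,\ h(y)\ge2^{-j}\},$$
with $\sup\emptyset=0$. Let $\pi_j$ be the supremum, over starting points outside $B(\omega,r_{j+1})$, of the probability of entering $B(\omega,r_j)$ with $h<2^{-j}$ at all earlier times. On this event, \eqref{chain} shows that each step ending in $B(\omega,4r)$, up to the entrance time, has length and distance from $\Sn$ at most $\delta_j=C2^{-cj}r$. Divide $B(\omega,r_{j+1})\setminus B(\omega,r_j)$ into concentric annuli whose width is a large multiple of $\delta_j$. By \eqref{travel}, a walk that enters one of them by such a step reaches the next with probability at most $1/2$. Hence
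$$\pi_j\le C\exp\big(-c\,2^{cj}/(j+1)^2\big).$$

Now start at $y\notin B(\omega,r_{j+1})$, and stop when $h\ge2^{-j}$ or when the walk enters $B(\omega,r_j)$. Since $Pp=p$ and $Ph\le h$, we get $p(y)\le M_jh(y)+\pi_j$. Therefore $M_{j+1}\le M_j+2^{j+1}\pi_j$, and $\sup_jM_j\le C$. Taking $y=0$ completes the proof of \eqref{green}. In particular, $\mu$ is doubling.

Since $v>0$, Lemma \ref{walk} gives $\mathbb E_0\sum_kN(Y_k)^{1/(n-1)}\le Cv(0)$. By \eqref{green}, the function $F=\sum_xN(x)^{1/(n-1)}\chi_{S_x}$ belongs to $L^1(\mu)$. As $F^{n-1}\ge\sum_xN(x)\chi_{S_x}$, Lemma \ref{tilt} finishes the proof.
\end{proof}

We turn to the construction of mappings. Boxes in $\R^n$ are closed and parallel to the axes. The \emph{octants} of a box are the $2^n$ boxes obtained by bisecting its sides. A point is \emph{above} a box if its last coordinate exceeds that of every point of the box.

Let $\Omega$ be as in Section \ref{finite}. A \emph{plan} on $\Omega$ consists of a PL map $F_0:\Omega\to\R^n$ and a set of points $p\in\Omega$, called \emph{stations}, each with a box $U_p$ such that $F_0(p)\in\inte U_p$. The stations are partitioned into \emph{chains} $(p_j)$, indexed by finite or infinite intervals of integers. We require the following.
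\begin{enumerate}
\item[(P1)] The chains lie, in their order, on disjoint polygonal arcs. The subarc from $p_j$ to $p_{j+1}$ has bounded length, and $F_0$ maps it monotonically, perhaps not strictly, onto $[F_0(p_j),F_0(p_{j+1})]$. Moreover, $U_{p_j}\subset\inte U_{p_{j+1}}$ and $F_0(p_{j+1})$ is above $U_{p_j}$.
\item[(P2)] For a fixed $k\ge1$, each point of $\Omega$ is joined to some station $p_j$ by a path of bounded length that $F_0$ maps into $\inte U_{p_j}\setminus U_{p_{j-k}}$. The last box is empty if $p_{j-k}$ does not exist.
\item[(P3)] Let $p$ be the last station of a chain and let $V$ be an octant of $U_p$. Then $6\,n!$ first stations $q$ of chains are assigned to $(p,V)$, and no station is assigned twice. For each such $q$, we have $V\subset\inte U_q$, the point $F_0(q)$ is above $V$, and $p$ is joined to $q$ by a path of bounded length that $F_0$ maps into $\inte U_q$.
\end{enumerate}
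The map $F_0$ may be degenerate everywhere.

\begin{lemma}\label{engine}
For every plan of finite type there is a positive PL map $G:\Omega\to\R^n$ of finite type such that each value $G(x)$ lies in $U_p$ for a station $p$ at bounded distance from $x$. The map $G$ is obtained from the plan by local rules.
\end{lemma}

\begin{proof}
All choices are made as in Section \ref{finite}. By compactness and finite type, the strict inclusions and inequalities in (P1)--(P3) hold with a margin that is a fixed multiple of the local scale. Below, ``small'' means small compared with this margin.

\smallskip
\textbf{Step 1: tubes.} The polygonal line through the points $F_0(p_j)$ of a chain crosses $\partial U_{p_j}$ exactly once, unless $p_j$ is last. Prolong this line and the arc of the chain slightly at their ends, if they have any. Surround both by thin tubes of the form $[-1,1]^{n-1}\times(\text{interval})$, so that each $\partial U_{p_j}$ that is crossed meets the target tube in a cross-section.

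A small change of $F_0$ gives a PL map $F$ that takes each tube in $\Omega$ positively and homeomorphically onto its target tube. By general position, we can make $F$ nondegenerate on all other $n$-simplices as well. The first coordinate divides each tube into a left, a middle and a right third. Subdivide $\Omega$ so finely that the images of the simplices are small, and also much smaller than the gaps between the images of the left and right thirds of nearby tubes.

Assign each negatively mapped simplex $\Delta$ to a station $p_j$ given by (P2) for one of its points. Let $m\ge1$ bound the number of simplices assigned to one station, and set $D=(4k+1)m$.

\smallskip
\textbf{Step 2: sheets.} The \emph{sheet} of a chain is the set $\bigcup_jU_{p_j}$, with two modifications. If there is no first station, we remove the point $\bigcap_jU_{p_j}$. If there is a last station $p$, we attach a second copy of $U_p$, the \emph{lid}, along $\partial U_p$. The sheet is a manifold without boundary. Its natural map to $\R^n$, again called $F$, is positive except on the lid. Triangulate each octant of the lid into $n!$ simplices in the standard way. For the purposes of finite type, $U_{p_j}\setminus U_{p_{j-1}}$ is counted as located at $p_j$, and the lid at $p$.

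For each chain take $3D$ pairs of copies of its sheet. Each pair consists of a \emph{main} and an \emph{auxiliary} sheet. Give each copy its own \emph{core}, a longitudinal line in the interior of the tube that passes all the stations. Place the cores of $D$ pairs in each third, and surround the cores by disjoint $(n-1)$-dimensional ribbons. Each core and ribbon has a copy, its $F$-image, in the corresponding sheet.

\smallskip
\textbf{Step 3: defects.} Let $\Delta$ be a negatively mapped simplex of $\Omega$ or of a lid. Let $\tau\subset\inte\Delta$ be a concentric simplex, and let $\Delta^+$ be a slight concentric enlargement of $F(\Delta)$. Keep $F$ on $\partial\Delta$. Redefine it to map $\Delta\setminus\inte\tau$ homeomorphically onto $\Delta^+\setminus\inte F(\Delta)$, and $\tau$ affinely onto $\Delta^+$. Now $F$ is positive except on the disjoint simplices $\tau$, which we call \emph{defects}.

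We give each defect a pair of sheets. Suppose first that $\Delta\subset\Omega$ is assigned to $p_j$. Then $\Delta^+$ misses the image of the left or of the right third of the tube of this chain, and we take a pair from that third. By the choice of $D$, we can arrange that defects assigned to $p_i$ and $p_j$ get different pairs whenever $|i-j|\le2k$.

Over an octant $V$ of a last box, the lids of the chain contain $6\,n!\,D$ defects. We give them, one each, the $6\,n!\,D$ middle pairs of the chains assigned to $V$ in (P3). The images of their cores lie above $\Delta^+$.

In both cases, let $\tau'$ be the copy of $\Delta^+$ in the main sheet of the pair. The simplices $\tau'$ are disjoint from each other and from the cores.

\smallskip
\textbf{Step 4: arcs.} For each defect we choose an arc $\alpha$ from a point of $\partial\tau$ to the point of $\partial\tau'$ with the same image. The arc may pass between $\Omega$ and a sheet at a point of the core. It must then arrive transversally on one side of the ribbon and leave from the opposite side of the other copy of the ribbon.

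If $\tau\subset\Omega$, the arc follows the path of (P2) to $p_j$, passes to the main sheet, and continues to $\tau'$. It makes small detours around defects. Its image stays in $\inte U_{p_j}\setminus U_{p_{j-k}}$.

Suppose that $\tau$ lies in a lid, over the octant $V$ of $U_p$, and that its pair belongs to the chain starting at $q$. Let $W$ be a vertical face of $U_p$ that meets $V$. The arc follows the $(n-1)$-skeleton of $V$ to $W$, and then runs in $W$ to the projection of $F_0(p)$. From there it goes horizontally through the positive part of its own sheet to the core near $F_0(p)$. This segment lies in the box $\inte U_q$. It can meet only those simplices $\tau'$ that come from defects in $\Omega$; these are small, and we go around them. The arc then passes to $\Omega$, follows the path of (P3) to $q$, passes to the main sheet, and continues to $\tau'$. Its image stays in $\inte U_q$.

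In both cases, we also join $\alpha$ to the core of the auxiliary sheet by a short arc $\beta$ in the tube, near $p_j$ or $q$. The last segment of $\beta$ lies in the ribbon. Let $\Gamma$ be the copy of $F(\alpha\cup\beta)$ in the auxiliary sheet.

Off the defects and a set of dimension $n-2$, the map $F$ is a local homeomorphism. Since $n\ge3$, general position lets us arrange the following. The arcs avoid that exceptional set. The map $F$ is injective on $\alpha\cup\beta$, except that it identifies the ends of $\alpha$. The graphs $\alpha\cup\beta$ and $\Gamma$ of all defects are disjoint, and they meet the cores and the simplices $\tau,\tau'$ only at the prescribed points.

\smallskip
\textbf{Step 5: attaching the sheets.} Narrow the ribbons so much that they meet these graphs only at the prescribed crossings and in the last segments of the arcs $\beta$ and their copies. Shorten each $\beta$ so that it ends on the edge of its ribbon. Glue each sheet crosswise to $\Omega$ along its ribbon, and call the resulting manifold $\Omega'$.

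Topologically, we have replaced a lens by a sheet with a lens removed. The spheres $\partial U_{p_j}$ crossed by the ribbon cut both the lens and its complement in the sheet into balls, by Section \ref{slits}. Each sphere is itself divided into two disks with a common boundary. Map one disk to the other, fixing their boundary, and extend over the balls. This maps the complement onto the lens and fixes their common boundary. Hence there is a PL homeomorphism $\Omega\to\Omega'$ of finite type that moves points a bounded distance.

\smallskip
\textbf{Step 6: cancellation.} Fix a defect. Let $E$ be a thin regular neighborhood of $\tau\cup\alpha\cup\tau'\cup\beta$, taken before the auxiliary sheet is attached. It is a ball. Let $H$ be a thin regular neighborhood of $\Gamma$ in the auxiliary sheet. We choose them to meet the ribbon of that sheet in corresponding half-disks $s$. Gluing $E$ and $H$ crosswise along $s$ gives a compact submanifold $Y\subset\Omega'$. The sets $Y$ of different defects can be taken disjoint.

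Form $E'$ from $E$ by removing the interiors of $\tau$ and $\tau'$ and identifying their boundaries by means of $F$. Just outside $\tau$ the map $F$ takes values inside $\Delta^+$, and just outside $\tau'$ it takes values outside $\Delta^+$. So $E'$ is an oriented manifold on which $F$ is positive. The arc $\alpha$ becomes a loop, and $F$ embeds a neighborhood of $\alpha\cup\beta\cup s$. Extend $s$ to a slit $s'$ by a narrow ribbon along $\beta$ and a narrow two-sided ribbon around the loop $\alpha$. Let $Y'$ be obtained by gluing $E'$ and $H$ crosswise along $s'$ and its copy. Then $F$ is positive on all of $Y'$, and $(Y',F)$ agrees with $(Y,F)$ near the boundary.

We claim that there is a PL homeomorphism $Y\to Y'$ fixing the boundary. Let $L\subset E$ and $L'\subset E'$ be the lenses of $s$ and $s'$. They meet $\partial E$ in the same disk. Fix a homeomorphism $\psi$ from the complementary disk of $\partial E$ onto this disk, equal to the identity on their common boundary.

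Both $\overline{E\setminus L}$ and $L$ are balls. So there is a homeomorphism from the first to the second that extends $\psi$ and fixes their intersection.

The same holds for $\overline{E'\setminus L'}$ and $L'$. Indeed, they divide the sphere $\partial\tau=\partial\tau'$ into two disks with a common boundary. Cutting $L'$ along its disk gives a neighborhood of a tree, which is a ball. Cutting $\overline{E'\setminus L'}$ along its disk gives $E$ with the ball $\tau\cup L'\cup\tau'$ removed, which is again a ball. We map one disk to the other and extend over these balls.

The gluing maps extend over the lenses. The two homeomorphisms therefore identify both $Y$ and $Y'$ with $H$, and they do so in the same way on the boundary. This proves the claim.

Replace every $Y$ by $Y'$, and let $G$ be the composition of $F$ with the homeomorphisms of Steps 5 and 6. It is positive and of finite type. The assertion about its values follows from (P2), (P3) and the definition of the sheets.
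\end{proof}

Our first plan lives on the tiled ball of Section \ref{cubes}. It is based on a strictly superharmonic function on the tree of cubes. In the next lemma, the constants depend only on $n$, $C_\mu$ and $M$.

\begin{lemma}\label{potential}
Let $\mu$ be doubling, and let $b\ge0$ be a function on the cubes with $\sum_Qb(Q)\chi_Q\in L^{20}(\mu)$. Then there are functions $v,\rho\ge0$ on the cubes, a constant $c_0>0$, and probability vectors $\pi_Q$ on the children $Q'$ of each $Q$, such that $\pi_Q(Q')\le2\mu(Q')/\mu(Q)$ and
\begin{align}
v(Q)&=\sum_{Q'}\pi_Q(Q')v(Q')+c_0\rho(Q),\label{v1}\\
\rho(Q)&\ge b(Q)\big(1+\min_{Q'}v(Q')\big)^{19/20}.\label{v2}
\end{align}
Moreover, if $P$ meets $Q$ and belongs to the same or the next generation, then
\begin{equation}\label{v3}
\rho(P)+|v(P)-v(Q)|\le C\rho(Q).
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta>0$ be a lower bound for the ratios $\mu(Q')/\mu(Q)$. Set $v=\rho=0$ after some generation, and define them on the earlier generations by backward induction, as follows. Let $o(Q)$ be the oscillation of $v$ over the children of $Q$. Let $J(Q)$ be its oscillation over all cubes of the next generation that meet $Q$. Put
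\begin{gather*}
g(Q)=J(Q)+c_0\max_{Q'}\rho(Q')+b(Q)\big(1+\min_{Q'}v(Q')\big)^{19/20},\\
\rho(Q)=\max_P\,2^{-l(P,Q)}g(P).
\end{gather*}
Here $P$ runs over the generation of $Q$, and $l(P,Q)$ counts the steps from $P$ to $Q$ through touching cubes of that generation. Obtain $\pi_Q$ from the ratios $\mu(Q')/\mu(Q)$ by moving the mass $\eta$ from a child where $v$ is largest to one where it is smallest. Define $v(Q)$ by \eqref{v1}. Then \eqref{v2} and \eqref{v3} hold.

Write $\|\phi\|=\sum_Q\mu(Q)\phi(Q)$. Multiplying \eqref{v1} by $\mu(Q)$ and summing gives $0\le v(\Sigma)=c_0\|\rho\|-\eta\|o\|$. Thus $e=o+c_0\rho$ satisfies
\begin{equation}\label{small}
\|e\|\le Cc_0\|\rho\|,
\end{equation}
where, for the rest of this proof, $C$ is independent of $c_0$.

We have $|v(Q)-v(Q')|\le e(Q)$ for each child $Q'$. So the difference of $v$ on two touching cubes of one generation is at most twice the sum of $e(P)$ over their ancestors $P$, up to the first common one. For each such $P$, both cubes meet the boundary of a child of $P$. The cubes that lie $i$ generations below $P$ and meet such a boundary have total measure at most $CM^{-\gamma i}\mu(P)$. Hence $\|J\|\le C\|e\|$.

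Next, $\sum_Q2^{-l(P,Q)}\mu(Q)\le C\mu(P)$ by doubling, and so $\|\rho\|\le C\|g\|$. Finally, the function $\sup_Qv(Q)\chi_Q$ is at most $\sum_Qe(Q)\chi_Q$, whose integral is $\|e\|$. By \eqref{small} and H\"older's inequality,
$$\|\rho\|\le Cc_0\|\rho\|+C\Big\|\sum_Qb(Q)\chi_Q\Big\|_{L^{20}(\mu)}\big(1+Cc_0\|\rho\|\big)^{19/20}.$$
For small $c_0$, this bounds $\|\rho\|$ and $\|e\|$ independently of the generation at which we started. A diagonal argument completes the proof.
\end{proof}

We use this function to map the ball into a half-space, with strong expansion near the points $a_j$.

\begin{lemma}\label{expand}
Assume (ii) and let $t_0\ge1$. There is a nonconstant $K(n,C_\mu)$-quasiregular mapping $h:\Bn\to\{y_n>0\}$ such that the following hold for every $j$, with $t_j=h_n(a_j)$.
\begin{enumerate}
\item[(a)] We have $t_j\ge t_0$, and at most $t_j^{1/(20n)}$ terms of the sequence lie in $B_d(a_j,2)$.
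\item[(b)] The component of $h^{-1}\big(B(h(a_j),t_j^{9/10})\big)$ containing $a_j$ has hyperbolic diameter at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $M$ so that (M) holds for the doubling constant given by Lemma \ref{tilt} with $q=400n$. Let $N(Q)$ be the number of terms $a_j$ within hyperbolic distance $2$ of $T_Q$. By (ii), $\sum_QN(Q)\chi_Q\in L^1(\mu)$. After changing $\mu$ by Lemma \ref{tilt}, we may apply Lemma \ref{potential} to $b=N^{20n}$.

Let $A$ be large and $\varepsilon$ small; they are fixed below. We define $R(Q)>0$ and $x(Q)\in\R^{n-1}$ by induction, starting from $R(\Sigma)=1+A\rho(\Sigma)$ and $x(\Sigma)=0$. Writing $R,x,v,\rho$ for the values at $Q$, we set
$$U_Q=(x+[-R,R]^{n-1})\times[v+\varepsilon R,\ v+R],\qquad z_Q=(x,\ v+0.8R).$$
Primes denote the values at a child $Q'$. Each child is of one of two kinds:
\begin{align*}
\text{ordinary:}&\quad R'=\max\{2R,A\rho'\},&&x'=x;\\
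\text{low:}&\quad R'=\max\{0.9R,A\rho'\},&&x'\in x+\{-R/2,R/2\}^{n-1}.
\end{align*}
Let $\bar v=v-c_0\rho$, which is the $\pi_Q$-mean of $v'$.

\smallskip
\textbf{Case 1.} Some child satisfies $v'\le\bar v-2\varepsilon R$. We call one such child the \emph{successor} of $Q$, and declare all children ordinary.

\textbf{Case 2.} There is no such child. Markov's inequality, applied to $v'-\bar v+2\varepsilon R$, shows that the children with $v'\le\bar v+\varepsilon R/20$ have $\pi_Q$-mass at least $1/41$. Their $\mu$-measure is then at least $\mu(Q)/82$. By (M), we can assign $6\,n!$ of them to each octant $V$ of $U_Q$, all disjoint from each other and from $\partial Q$. Those assigned to an octant $V$ in the lower half of $U_Q$ are low, with $x'$ the center of the horizontal projection of $V$. All other children are ordinary.

\smallskip
Two low cubes of the same generation never touch, and touching cubes of the same generation with different parents are both ordinary. By induction and \eqref{v3}, touching cells $T_P$ and $T_Q$ therefore satisfy
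\begin{equation}\label{near}
R(P)\le C_1R(Q),\qquad|x(P)-x(Q)|_\infty\le\tfrac12\max\{R(P),R(Q)\},
\end{equation}
with $C_1\ge1$ independent of $A$ and $\varepsilon$. Since $R\ge A\rho$, we can fix $A\ge1$ so that also
\begin{equation}\label{near2}
|v(P)-v(Q)|\le\min\{R(P),R(Q)\}/(100C_1).
\end{equation}
Then we fix $\varepsilon\le1/(100C_1)$ so that $\varepsilon A\rho'\le c_0\rho$ for all children.

We now define the plan. Triangulate the ball with finite type, with the cells as subcomplexes. At the barycenter of a simplex, let $F_0=z_Q$, where $T_Q$ has the largest $R$ among the cells containing that simplex. Extend $F_0$ affinely over the barycentric subdivision. On the dual graph of the triangulation, $F_0=z_Q$ inside $T_Q$, and $F_0$ runs along $[z_Q,z_{Q'}]$ on an edge from $T_Q$ to $T_{Q'}$. Each cell $T_Q$ gets one station, at a vertex of the dual graph, with the box $U_Q$. The chains are given by the successor relation. Their arcs are simple paths of the dual graph through the successive cells, and we place the stations on these paths.

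For a successor, the bottom of $U_{Q'}$ is at height
$$v'+\varepsilon R'\le(\bar v-2\varepsilon R)+2\varepsilon R+c_0\rho=v .$$
Also $v'+0.8R'\ge v+1.59R$. This gives (P1).

For a low child, the bottom is at height
$$v'+\varepsilon R'\le(\bar v+0.05\varepsilon R)+0.9\varepsilon R+c_0\rho=v+0.95\varepsilon R .$$
The top is at height at least $v+0.89R$, and $z_{Q'}$ is at height at least $v+0.71R$. Hence $\inte U_{Q'}$ contains $z_Q$ and the assigned octant, and $z_{Q'}$ is above that octant. For an ordinary child, the bottom is at height at most $v+0.02R$, and $z_{Q'}$ is at height at least $v+1.59R$. So the same conclusions hold for the upper octants. This gives (P3).

Consider a point in the barycentric simplex of a flag $\Delta_0\subset\dots\subset\Delta_n$, and let $z_Q$ be the value at the barycenter of $\Delta_0$. The values at the other vertices are points $z_P$ with $R(P)\le R(Q)$ and $T_P$ touching $T_Q$. By \eqref{near} and \eqref{near2}, they lie in the convex set
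$$\inte U_Q\cap\{y_n>v(Q)+R(Q)/(2C_1)\}.$$
So does the image of the path that goes to the barycenter of $\Delta_0$ and then, with $F_0$ constant, to the station of $Q$. Along a chain, $R$ at least doubles at each step. Hence the box $k$ steps before $Q$ has its top at height at most $v(Q)+R(Q)/(100C_1)+2^{-k}R(Q)$. This gives (P2) for large $k$.

All these relations hold with margins $cR(Q)$. Let $r(T_Q)$ be the largest power of $2$ not exceeding $R(Q)$. Round the coordinates of $z_Q$ and $U_Q$ to multiples of $2^{-m}r(T_Q)$, for a large fixed $m$. The plan then has finite type, and Lemma \ref{engine} gives a quasiregular map $G$ with
$$cR(Q)\le G_n\le v(Q)+CR(Q)\quad\text{on }T_Q .$$

Suppose that $a_j\in T_Q$, so that $b(Q)\ge1$. By \eqref{v2} and \eqref{v3},
$$cN(Q)^{20n}\le G_n(a_j)\le CR(Q)^{20/19}.$$
Let $h=\Lambda G$ with a large constant $\Lambda$. Then (a) holds. The scale of $h$ on $T_Q$ is $\Lambda r(T_Q)\ge c\Lambda^{1/20}t_j^{19/20}$, so (b) follows from (D).
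\end{proof}

The second plan gives a mapping that is bounded on the half-space, and in which arbitrary clusters of zeros can be created by local modifications.

\begin{lemma}\label{zeros}
There are constants $K_0,C_0,t_0$, depending only on $n$, and a nonconstant $K_0$-quasiregular mapping $\Phi:\R^n\to\R^n$ with $|\Phi|\le C_0$ on $\{y_n>0\}$, such that the following holds. Let $t\ge t_0$. Let $A$ be a list of $N\le t^{1/(20n)}$ points in a ball of radius $t/4$ centered at height $t$. Then there is a $K_0$-quasiregular mapping $\Phi_A:\R^n\to\R^n$ such that
\begin{enumerate}
\item[(a)] $\Phi_A(y)=\Phi(y)$ if $\dist(y,A)\ge5t^{3/4}$, and $|\Phi_A|\le C_0$ on $\{y_n>0\}$;
\item[(b)] $|\Phi_A(y)|=O(|y-a|^{m\log2})$ as $y\to a$, if $a$ occurs $m$ times in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants depend only on $n$, and $t$ is large. Write $R=t^{3/4}$, $d_A=\dist(\cdot,A)$ and $\Omega=\R^n\setminus A$. Let $0\le\chi\le1$ be smooth, with $\chi=1$ for $d_A\le R$, $\chi=0$ for $d_A\ge2R$, and $|D^k\chi|\le CR^{-k}$ for $k\le2$. Set
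$$u(y)=-y_n+\chi(y)\sum_{a\in A}\log|y-a|,\qquad\psi(y)=\Big(\sum_{a\in A}|y-a|^{-2}\Big)^{1/2},\qquad\frac1\delta=|\nabla u|+\chi\psi .$$
We shall find a family of paths along which $u$ increases, and use them as the chains of a plan. The mapping $\Phi$ is the result of the same construction for $A=\emptyset$, where $u=-y_n$ and $\delta=1$.

Where $d_A<R$, we have $\Delta u=(n-2)\psi^2$, $|D^2u|\le\psi^2$ in the operator norm, $|D^3u|\le C\psi^3$ and $|\nabla\psi|\le\psi^2$. With $\nu=\nabla u/|\nabla u|$, it follows that
$$\Delta_nu:=\operatorname{div}(|\nabla u|^{n-2}\nabla u)=|\nabla u|^{n-2}\big(\Delta u+(n-2)u_{\nu\nu}\big)\ge0$$
there. Where $d_A\ge100N$, we have $|\nabla u+e_n|\le1/50$ and $1/2\le\delta\le2$. Where $d_A\ge R$, we have $|D^2u|\le\kappa:=CNR^{-2}\log t$. Consequently $\delta$ is $C$-Lipschitz, $\delta\le d_A$ and $|D^2u|\le C\delta^{-2}$ throughout $\Omega$. The metric $|dy|/\delta$ is complete on $\Omega$.

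\smallskip
\textbf{Step 1: an ascending transport.} Let $g=\delta|\nabla u|\le1$ and $d\lambda=g^{n-2}\delta^{-n}dy$. Let $\Theta_s$ be the flow of the $C$-Lipschitz field $\delta^2\nabla u$. Its speed in the metric $|dy|/\delta$ is at most $1$. The product of this field and the density of $\lambda$ is $|\nabla u|^{n-2}\nabla u$, and therefore
\begin{equation}\label{slack}
\lambda-(\Theta_1)_*\lambda=\int_0^1(\Theta_s)_*(\Delta_nu\,dy)\,ds .
\end{equation}
Along the flow, $du/ds=g^2$ and $|dg/ds|\le Cg$. Thus $u\circ\Theta_1\ge u+cg^2$.

Points with $g(y)<\varepsilon$, for a small $\varepsilon$, need separate treatment. They satisfy $d_A(y)<100N$. The function $\tilde u(z)=u(y+\delta(y)z)-u(y)$ has $|\nabla\tilde u(0)|<\varepsilon$, and $|D^3\tilde u|\le C$ for $|z|\le1/2$. The formula for $\Delta u$ shows that the largest eigenvalue $\beta$ of $D^2\tilde u(0)$ lies in $[1/12,1]$. Let $e$ be a corresponding unit eigenvector. Fix a small $\theta>0$, and assume that $\varepsilon\le\theta^2$. On the ball $|z-\theta e|\le\theta^2$ we have
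$$\nabla\tilde u=\beta\theta e+O(\theta^2),\qquad\tilde u=\beta\theta^2/2+O(\theta^3),\qquad\tilde u_{\nu\nu}\ge\beta/2 .$$
So $g$, $u-u(y)$ and $\delta^n\Delta_nu$ are at least $c$ on the corresponding ball in $\Omega$. Let $B_y$ be the concentric ball of half the radius. By \eqref{slack}, the measure $\lambda-(\Theta_1)_*\lambda$ has density at least $c\delta^{-n}$ on $B_y$. These constants do not depend on $\varepsilon$.

Transport $\lambda$ as follows. If $g(y)\ge\varepsilon$, send the mass at $y$ to $\Theta_1(y)$. Otherwise spread it uniformly over $B_y$. The mass of the second kind arrives with density at most $C\varepsilon^{n-2}\delta^{-n}$. Since $n\ge3$, we can fix $\varepsilon$ so that this is less than the density $c\delta^{-n}$ found above. Then each move has bounded length in $|dy|/\delta$ and increases $u$ by at least a constant $c_1\in(0,1/2)$. By \eqref{slack}, the transported measure is at most
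$$\lambda+C\kappa\,\chi_Y\,dy,\qquad Y=\{R/2\le d_A\le3R\}.$$

\smallskip
\textbf{Step 2: a flow between cells.} Tile $\Omega$ by the maximal dyadic cubes $T$ with $\diam T\le c_2\inf_T\delta$, where $c_2$ is small. Let $u(T)$ be the value at the center of $T$. The transport defines a flow between cells, and each edge $T\to T'$ that is used satisfies $u(T')\ge u(T)+c_1/2$. By Step 1, every cell is at bounded distance from a cell of $\lambda$-measure at least $c$. Multiply the flow by a large fixed power of $2$, so that these cells have outflow at least $1$. We can also ensure that each cell in $\{d_A\ge3R\}$ sends a fixed integer amount to its translate by $-e_n$. The inflow of a cell can exceed its outflow only if the cell meets $Y$, and then by at most $C\kappa$.

\smallskip
\textbf{Step 3: removing the excess.} We use a set of \emph{sources} that does not depend on $A$ or $t$. For each $i\ge1$, tile the slab $0\le y_n\le2^{4ni}$ by dyadic cubes of side $2^{5i}$. In each cube choose a source whose first $n-1$ coordinates are odd multiples of $2^{i-1}$. A column of $2^{(4n-5)i}$ cubes offers $2^{(4n-4)i}$ such positions. So we can place all sources on distinct vertical lines.

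For each source $z$, add a unit flow through the cells containing $z,z-e_n,z-2e_n,\dots$. If this ray meets $\{d_A<100N\}$, first replace each of its points $y$ by $y+\chi(y)\xi$. Here $\xi$ is horizontal, $|\xi|\le CN^2$, and the whole line translated by $\xi$ misses $\{d_A<100N\}$. The rays that reach height $t/2$ are $ct^{1/(4n)}$-separated, and $N^2\le t^{1/(10n)}$. So the shifted rays stay separated, and $u$ increases by at least $1/2$ at each of their steps. The cell of each source, shifted or not, has gained a unit of outflow and no inflow.

Let $i$ be minimal with $2^{4ni}\ge2t$, and let $\ell=2^{5i}$. Then $\ell^n\le Ct^{5/4}$, and $\ell$ is much smaller than $R$. For a cell with an excess and with center $y$, choose a source within distance $n\ell$ of $y-10n\ell e_n$. Send the excess to that source along a straight segment, in steps of length between $1$ and $2$. These segments stay in $\{R/4\le d_A\le4R\}$, and each step increases $u$ by at least $1/2$. A cell is met by at most $C\ell^n$ of them, and so receives at most
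$$C\ell^n\kappa\le CNt^{-1/4}\log t<1 .$$
Now the outflow of every cell is bounded and is at least its inflow.

\smallskip
\textbf{Step 4: the plan.} We apply the integrality theorem for network flows, together with a compactness argument. It lets us round the amount on each edge, and the total outflow of each cell, to an adjacent integer, so that the outflow is still at least the inflow. Integer amounts are unchanged. Outside a bounded enlargement of $\{d_A\le4R\}$, the result is therefore the flow for $A=\emptyset$.

At each cell, match the incoming units with outgoing ones by a fixed rule. This decomposes the flow into paths that continue forward indefinitely. Each step increases $u$ by an amount between $c_1/2$ and $C$. Each cell is met by boundedly many paths and lies at bounded distance from one of them.

Let $k(T)=\lfloor u(T)\rfloor$ and $r(T)=2^{k(T)}$. For each path and each integer $j$ not less than the infimum of $k$ on it, put a station $p_j$ in the first cell of the path with $k\ge j$. Set $U_{p_j}=[-2^j,2^j]^n$. Join consecutive stations by disjoint polygonal arcs of bounded length. Let $F_0=\phi e_n$, where $\phi$ is a PL function that is comparable to $r(T)$ on $T$, is monotone on the arcs, and satisfies $\phi(p_j)=\frac342^j$. Then (P1) holds, and (P3) is void. For (P2), go to a nearby chain and follow it through sufficiently but boundedly many stations.

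The tiling, the integer flow and the differences of $k$ have only finitely many local types, independently of $A$ and $t$. So these plans have a common finite list of types. Lemma \ref{engine} gives $K_0$-quasiregular maps $\Phi$ on $\R^n$ and $\Phi_A$ on $\R^n\setminus A$, with $|\Phi|\le C2^{-y_n}$ and $|\Phi_A|\le C2^u$. By locality, they agree where $d_A\ge5R$. Since $u\le0$ on $\{y_n>0\}$, we obtain (a). The bound by $C2^u$ also gives (b), and the isolated singularities at $A$ are removable.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Assume (i). After scaling, $f$ maps into $\Bn$. Each $a_j$ lies in some $B_d(x,1)$ with $x\in X$, and then $\tilde\mu(S_{a_j})\le C\tilde\mu(S_x)$ by doubling. So Lemma \ref{necessity} gives (ii).

Assume (ii). Then the sequence has no accumulation point in $\Bn$. Take $\Phi$, $K_0$ and $t_0$ from Lemma \ref{zeros}, increasing $t_0$ if necessary. Repeat every term of the sequence $\lceil2K_0\rceil$ times, which preserves (ii). Let $h$ be given by Lemma \ref{expand} for the new sequence.

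For a finite set $I$ of indices, put
$$W_I=\bigcup_{j\in I}B(h(a_j),t_j^{4/5}).$$
Call $I$ a \emph{cluster} if $W_I$ is connected and the points $a_j$, $j\in I$, lie in a single component $O_I$ of $h^{-1}(W_I)$ whose hyperbolic diameter is at most $1$. By Lemma \ref{expand}(b), singletons are clusters.

If $I$ and $I'$ are clusters and $O_I\cap O_{I'}\ne\emptyset$, then $I\cup I'$ is a cluster. To see this, choose $i\in I\cup I'$ with $t_i$ largest. By Lemma \ref{expand}(a), $I\cup I'$ has at most $t_i^{1/(20n)}$ elements. The connected set $W_{I\cup I'}$ is therefore contained in $B(h(a_i),t_i^{9/10})$, and Lemma \ref{expand}(b) applies. Each index belongs to only finitely many clusters. Hence the maximal clusters partition the indices, and their sets $O_I$ are disjoint and form a locally finite family.

For a maximal cluster $I$, apply Lemma \ref{zeros} to the list $A_I=(h(a_j))_{j\in I}$, with $t=\max_{j\in I}t_j$. Then $\Phi_{A_I}=\Phi$ outside a compact subset of $W_I$. Define
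$$f=\Phi_{A_I}\circ h\ \text{ on each }O_I,\qquad f=\Phi\circ h\ \text{ elsewhere}.$$
Since $h(\partial O_I)\subset\partial W_I$, the two formulas agree near $\partial O_I$. Thus $f$ is nonconstant and $K(n,C_\mu)$-quasiregular, and $|f|\le C_0$.

Suppose that a point $a\in O_I$ occurred $m$ times in the original sequence. Then $h(a)$ occurs at least $2K_0m$ times in $A_I$. By Lemma \ref{zeros}(b) and \eqref{index}, we have $f(a)=0$ and
$$i(a,f)\ge i(h(a),\Phi_{A_I})\ge(2K_0m\log2)^{n-1}/K_0\ge m .$$
This proves (i).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
Condition \eqref{classical} is (ii) for surface measure, which gives the first assertion.

For the others, use the cubes of Section \ref{cubes} with $M=3$, and let $\sigma$ be normalized area on $\Sigma$. Consider the measure on $[0,1]$ that divides the mass of every triadic interval among its thirds in the proportions $\frac14,\frac12,\frac14$. Its $(n-1)$-fold product on each face gives, after normalization, a doubling measure $\mu$ on $\Sigma$. The sum of $\sqrt{\mu(Q)\sigma(Q)}$ over generation $k$ decreases geometrically in $k$. Hence $\sum_Q\min\{\mu(Q),\sigma(Q)\}<\infty$.

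Let $Z_1$ consist of the centers of the cells $T_Q$ with $\mu(Q)\le\sigma(Q)$, and let $Z_2$ consist of the remaining centers. Then $Z_1$ satisfies (ii) with $\mu$, and $Z_2$ satisfies \eqref{classical}. Their union violates (ii), because $\sum_Q\nu(Q)=\infty$ for every probability measure $\nu$. In particular, $Z_1$ satisfies (i) but not \eqref{classical}.
\end{proof}

\end{document}
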